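\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{oss}[lemma]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title{On the existence of proper invariant sets on fiberwise convex energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a compact regular energy level of a Tonelli Hamiltonian with $n\geq 2$ degrees of freedom. Using the free-time Lagrangian action functional, we show that $\Sigma$ carries a periodic orbit or an orbit without conjugate points. We deduce that the flow on $\Sigma$ is never minimal if the configuration space is $\R^n$. This answers Herman's question on minimal hypersurfaces of $\R^{2n}$, in every dimension, for fiberwise convex Hamiltonians. We also discuss closed configuration spaces and electromagnetic systems.
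\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected manifold of dimension $n\geq 2$, not necessarily compact, and let $H:T^*M\to\R$ be a Tonelli Hamiltonian: $H$ is smooth, and on each fiber it is superlinear with positive definite Hessian. By a \textit{regular energy surface} with energy $k$ we mean a compact connected component $\Sigma$ of $H^{-1}(k)$ on which $dH$ does not vanish. Its projection $N\subseteq M$ is the \textit{Hill region}. The Hamiltonian flow on $\Sigma$ is \textit{minimal} if all its orbits are dense, that is, if $\Sigma$ has no non-empty proper closed invariant subset. This paper deals with the following

\begin{question}
Can the flow on a regular energy surface be minimal?
\end{question}

Herman \cite{Her98} asked this for arbitrary compact hypersurfaces of $\R^{2n}$. For $n=2$ the answer is negative, by a theorem of Fish and Hofer \cite{FH23} which was later refined in \cite{CP24,Pra24}. These proofs use holomorphic curves in dimension four. For $n\geq 3$, Ginzburg and Niche \cite{GN15} have excluded unique ergodicity. To our knowledge, minimality has been excluded only in situations where a periodic orbit is known to exist, and for general hypersurfaces periodic orbits can be absent \cite{Gin95}.

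The question is open already for the \textit{electromagnetic Hamiltonians}
\begin{equation}\label{em}
H(q,p)=\tfrac12|p-\vartheta_q|^2+V(q),
\end{equation}
where $\vartheta$ is a one-form and $V$ is a function. If $\vartheta=0$, every regular energy surface carries a periodic orbit \cite{Bol78,Ben84}. If $d\vartheta\neq0$, this is known for almost every energy \cite{Str90,Con06}, but not for a prescribed one. Viterbo's theorem \cite{Vit87} does not help, since $\Sigma$ need not be of contact type (see Section \ref{examples}).

\begin{oss}
Fiberwise convexity by itself is compatible with minimality. The horocycle flow of a closed hyperbolic surface is minimal \cite{Hed36}, and it is the flow on an energy level of a non-exact magnetic system.
\end{oss}

Our starting point is the variational scheme which Asselle \cite{Ass16} uses for orbits with conormal boundary conditions, and which for loops goes back to Contreras \cite{Con06} (see also \cite{Abb13}). Orbits with energy $k$ are the critical points of the \textit{free-time action functional} $\A_k$. Below a Ma\~n\'e critical value this functional has a minimax geometry, and Struwe's monotonicity argument \cite{Str90} gives critical points for almost every $k$. At the remaining energies the scheme breaks down, because the periods may diverge. We show that this divergence produces an invariant set: the minimax orbits have bounded Morse index, so if they become long they must follow orbits without conjugate points.

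\begin{teo}\label{dichotomy}
Every regular energy surface of a Tonelli Hamiltonian carries a periodic orbit or an orbit without conjugate points.
\end{teo}

Orbits without conjugate points form a closed invariant set, and they cannot reach the boundary of the Hill region. This gives our main result.

\begin{teo}\label{main}
Let $\Sigma$ be a regular energy surface with Hill region $N\neq M$. Then $\Sigma$ contains a periodic orbit, or a non-empty closed invariant set which projects into the interior of $N$. In particular, the flow on $\Sigma$ is not minimal.
\end{teo}

The assumption $N\neq M$ always holds if $M$ is not compact.

\begin{coro}\label{herman}
For every $n\geq2$, no regular energy surface of a Tonelli Hamiltonian on $\R^{2n}=T^*\R^n$ is minimal. This applies to \eqref{em} for every Riemannian metric, every $\vartheta$ and every $V$.
\end{coro}

If $M$ is closed, two energy values enter the picture. With $L$ the Lagrangian dual to $H$, they are $e_0:=\max_q\min_pH(q,p)$ and the \textit{Ma\~n\'e critical value of the universal cover}
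$$c_u:=\inf\Big\{k\in\R\ \Big|\ \int\big[L(\gamma,\dot\gamma)+k\big]\,dt\geq0\ \text{ for all contractible loops }\gamma\Big\}\geq e_0 .$$

\begin{teo}\label{closed}
Let $M$ be closed. If the flow on a regular energy surface with energy $k$ is minimal, then $e_0<k\leq c_u$ and none of its orbits has conjugate points.
\end{teo}

\begin{coro}\label{scalar}
On a closed manifold with non-negative scalar curvature, for instance on a flat torus, no regular energy surface of \eqref{em} is minimal.
\end{coro}

Theorem \ref{dichotomy} also yields periodic orbits at every energy under a curvature condition. A classical instance is the motion in the gravitational field of a rotating body of positive density.

\begin{coro}\label{rotating}
Let $\Omega\in\R^3$ and $\Phi\in C^\infty(\R^3)$ with $\Delta\Phi>0$. Then every regular energy surface of
$H(q,p)=\frac12|p|^2-\Omega\cdot(q\times p)+\Phi(q)$
carries a periodic orbit.
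\end{coro}

\begin{oss}
We do not answer Herman's question for hypersurfaces which are not fiberwise convex. For closed $M$, Theorem \ref{closed} also leaves one case open, that of a level in $(e_0,c_u]$ entirely free of conjugate points. Whether such levels exist below $c_u$ is a question of G.~and M.~Paternain; see \cite{Con06}.
\end{oss}

The idea of bounding periods by an index estimate is not ours. Ginzburg and G\"urel \cite{GG09} used it near symplectic minima. Assenza \cite{Asz24}, whose argument is the closest to the one below, used it for magnetic flows with positive magnetic Ricci curvature. See \cite{ABM26} for recent results on periodic magnetic geodesics with low energy. These works produce periodic orbits under assumptions on the energy or the curvature. We make no such assumption in Theorem \ref{main}, and we use the failure of the period bound to find the invariant set.

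The paper is organized as follows:
\begin{itemize}
\item In Section \ref{functional} we set up the functional $\A_k$ and study it near critical points of large index.
\item In Section \ref{conjugate} we collect three facts on conjugate points.
\item In Section \ref{subcritical} we find periodic orbits of bounded index for almost every subcritical energy.
\item In Section \ref{invariant} we prove Theorems \ref{dichotomy}, \ref{main} and \ref{closed}.
\item In Section \ref{examples} we prove Corollaries \ref{scalar} and \ref{rotating} and give an example.
\end{itemize}

\section{The free-time Lagrangian action functional}\label{functional}

We identify $T^*M$ with $TM$ by the Legendre transform, so that $H$ becomes the energy $E(q,v)=d_vL(q,v)\cdot v-L(q,v)$. The function $h(q):=E(q,0)=\min_pH(q,p)$ is smooth. We first reduce everything to closed manifolds.

\begin{lemma}\label{reduction}
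Let $\Sigma$ be a regular energy surface with energy $k$.
\begin{enumerate}
\item If $N=M$, then $M$ is closed, $k>e_0$ and $\Sigma=H^{-1}(k)$.
\item If $N\neq M$, then $N$ is a compact domain with non-empty smooth boundary, and the points of $\Sigma$ over $\partial N$ have zero velocity. Moreover, after changing $M$ and $H$ outside a neighborhood of $N$, we may assume that $M$ is closed, $\min H<k<e_0$ and $\Sigma=H^{-1}(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fiber of $H^{-1}(k)$ over $q$ is a sphere of dimension $n-1\geq1$ if $h(q)<k$, the point of zero velocity if $h(q)=k$, and empty otherwise. The projection $H^{-1}(k)\to\{h\leq k\}$ is thus proper with connected fibers. Hence $N$ is a component of $\{h\leq k\}$, and $\Sigma$ is the part of $H^{-1}(k)$ lying over $N$. At the points of $N\cap\{h=k\}$ the condition $dH\neq0$ reads $dh\neq0$. Therefore $N$ is a compact domain with boundary $N\cap\{h=k\}$, and this boundary is empty exactly when $N=M$.

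If $N\neq M$, choose a compact connected neighborhood $U$ of $N$ with smooth boundary such that $h>k$ on $U\setminus N$. Let $\chi:U\to[0,1]$ be a cut-off function which equals $1$ near $N$ and $0$ near $\partial U$. We replace $M$ by the double of $U$, and $H$ by $\chi H+(1-\chi)(|p|^2+k+1)$.
\end{proof}

From now on and up to the end of Section \ref{subcritical}, $M$ is closed and carries a Riemannian metric. As usual \cite{Con06,Abb13}, we may modify $L$ outside any given compact set so that it is electromagnetic for large $|v|$. We always take this set to contain the zero section and the energy sublevels under consideration, which then remain unchanged because $E$ increases along the rays of each fiber. After the modification there are $a,b>0$ with
\begin{equation}\label{growth}
d_{vv}L[w,w]\geq2a|w|^2,\qquad E\geq a|v|^2-b,\qquad |L|\leq b\,(1+|v|^2).
\end{equation}

Let $\T=\R/\mathbb Z$ and $\MM:=H^1(\T,M)\times(0,+\infty)$. A point $(x,T)\in\MM$ stands for the $T$-periodic curve $\gamma(t)=x(t/T)$. The free-time action functional is
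$$\A_k:\MM\to\R,\qquad \A_k(x,T):=T\int_0^1\Big[L\Big(x(s),\frac{x'(s)}{T}\Big)+k\Big]\,ds .$$
It is differentiable with locally Lipschitz differential, and its critical points are the periodic orbits with energy $k$ (see \cite{Abb13,AS09}). We give $\MM$ the metric $g_{H^1}+T^{-2}dT^2$, which is complete.

\medskip
\noindent\textbf{The Palais-Smale condition.} Compactness can be lost only through long periods.

\begin{lemma}\label{PS}
Every Palais-Smale sequence $(x_i,T_i)$ for $\A_k$ at a level $c\neq0$, with $T_i$ bounded from above, has a converging subsequence.
\end{lemma}

\begin{proof}
The field $T\partial_T$ has unit length, so
$$T_i\,\partial_T\A_k(x_i,T_i)=\int_0^{T_i}\big[k-E(\gamma_i,\dot\gamma_i)\big]\,dt\longrightarrow0 .$$
If $T_i\to0$ along a subsequence, then \eqref{growth} gives first $\int_0^{T_i}|\dot\gamma_i|^2dt\to0$ and then $\A_k(x_i,T_i)\to0$, which is excluded. So the periods are bounded and bounded away from zero. Palais-Smale sequences with this property have converging subsequences by \cite[Proposition 3.12]{Con06} or \cite[Lemma 5.3]{Abb13}.
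\end{proof}

\noindent\textbf{Critical points of large index.} Let $z=(x,T)$ be a critical point of $\A_k$. We denote by $\ind(z)$ the maximal dimension of a space of smooth vector fields along $x$ on which the second variation of $\A_k(\cdot,T)$ is negative definite.

The next lemma says that families of small dimension can be pushed away from critical points of large index. It is a version of the argument of Lazer and Solimini \cite{LS88}. We include the proof because $\A_k$ need not be of class $C^2$.

\begin{lemma}\label{retraction}
Let $z$ be a critical point of $\A_k$ with $\ind(z)>d$, and let $\mathcal O$ be a neighborhood of $z$. Then there are an open neighborhood $W$ of $z$, a closed set $S\subset\mathcal O$, a number $\kappa>0$ and a continuous map $\Psi:\MM\setminus S\to\MM\setminus W$ such that:
\begin{enumerate}
\item $\Psi$ is the identity outside $\mathcal O$;
\item $\A_k(\Psi(w))\leq\A_k(w)-\kappa\,\dist(w,\Psi(w))^2$ for every $w\in\MM\setminus S$;
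\item every continuous map $u$ from a compact $d$-dimensional manifold with boundary to $\MM$ is a uniform limit of continuous maps which avoid $S$ and coincide with $u$ outside $u^{-1}(\mathcal O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=(x,T)$ and consider the chart $(\eta,\tau)\mapsto(\exp_x\eta,Te^\tau)$, defined near the origin of the Hilbert space $H^1(x^*TM)\oplus\R$. Let $f$ be the expression of $\A_k$ in this chart. Let $F$ be a $(d+1)$-dimensional space of smooth fields on which the second variation is negative definite, and write the points of the chart as $(\xi,y)\in F\oplus F^\perp$.

The second derivative of $f$ along $F$ is the integral of a continuous function of $(s,\tau,\eta(s),\nabla_s\eta(s))$. This function is bounded by a multiple of $1+|\nabla_s\eta|^2$, since $L$ is electromagnetic at infinity and the elements of $F$ are smooth. Hence $\partial^2_\xi f$ is continuous. We can thus find $r_0,\kappa_0>0$ such that the chart is a bi-Lipschitz map of $\{|\xi|\leq r_0,\ |y|\leq r_0\}$ into $\mathcal O$, and $\partial_\xi^2f\leq-2\kappa_0$ on this set.

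The function $f(\cdot,y)$ has a unique maximum point $\xi(y)$ on the ball $\{|\xi|\leq r_0\}$. This point depends continuously on $y$, and $\xi(0)=0$. Choose $r<r_0/4$ such that $|\xi(y)|\leq r_0/2$ for $|y|\leq2r$. Then $\zeta:=\xi-\xi(y)$ and $y$ are continuous coordinates on the open set $W':=\{|\zeta|<2r,\ |y|<2r\}$. Set
$$W:=\{|\zeta|+|y|<r\},\qquad S:=\{\zeta=0,\ |y|\leq r\},$$
and define
$$\Psi(\zeta,y):=\Big((r-|y|)\frac{\zeta}{|\zeta|},\,y\Big)\ \text{ on }\overline W\setminus S,\qquad \Psi:=\mathrm{id}\ \text{ outside }\overline W .$$
This map is continuous, avoids $W$ and satisfies (1). For a unit vector $e\in F$, the function $g(s):=f(\xi(y)+se,y)$ satisfies $g'(0)=0$ and $g''\leq-2\kappa_0$. Therefore
$$g(s_2)\leq g(s_1)-\kappa_0(s_2^2-s_1^2)\leq g(s_1)-\kappa_0(s_2-s_1)^2,\qquad 0\leq s_1\leq s_2\leq r,$$
which gives (2).

For (3), take a cut-off function $\beta$ with compact support in $u^{-1}(W')$ which equals $1$ near the compact set $u^{-1}(S)$. Approximate $\zeta\circ u$ uniformly on the support of $\beta$ by a smooth map $\zeta_1$ with values in $F$. Since $\dim F>d$, the image of $\zeta_1$ has measure zero, so after adding a small constant $\zeta_1$ has no zeros. Now replace $\zeta\circ u$ by $(1-\beta)\,\zeta\circ u+\beta\zeta_1$ and leave $y\circ u$ unchanged. The new map avoids $S$ where $\beta=1$. Elsewhere $u$ stays at a positive distance from $S$, so the new map avoids $S$ there too if the approximation is close enough.
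\end{proof}

\section{Orbits without conjugate points}\label{conjugate}

Let $\gamma:\R\to M$ be an orbit, and let $Q_\gamma$ be the second variation of the action on compactly supported Lipschitz vector fields along $\gamma$. In a trivialization of $\gamma^*TM$ it has the form
$$Q_\gamma(\xi)=\int\Big[\langle A\dot\xi,\dot\xi\rangle+2\langle B\xi,\dot\xi\rangle+\langle C\xi,\xi\rangle\Big]\,dt,\qquad A=d_{vv}L(\gamma,\dot\gamma),$$
with $C$ symmetric. A field $J$ is a Jacobi field if $P:=A\dot J+BJ$ satisfies $\dot P=B^{T}\dot J+CJ$. The orbit $\gamma$ has \textit{conjugate points} if some non-trivial Jacobi field vanishes twice. By Jacobi's classical theorem, this happens if and only if $Q_\gamma(\xi)<0$ for some $\xi$, which can be taken smooth. We use only this characterization.

Fix a regular energy surface $\Sigma$, and let $\mathcal N\subseteq\Sigma$ be the union of its orbits without conjugate points.

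\begin{lemma}\label{closedset}
The set $\mathcal N$ is closed and invariant.
\end{lemma}

\begin{proof}
Invariance is clear. Suppose that $Q_\gamma(\xi)<0$, with $\xi$ smooth and supported in $(-\tau,\tau)$. Orbits with nearby initial conditions, of any energy, are $C^\infty$-close to $\gamma$ on $[-\tau,\tau]$. Transporting $\xi$ to them gives fields with the same support and negative second variation.
\end{proof}

\begin{lemma}\label{period}
If $\mathcal N=\emptyset$, then there are a neighborhood $\mathcal U$ of $\Sigma$ and a number $\tau>0$ such that every periodic orbit $z=(x,T)$ contained in $\mathcal U$ satisfies
$$T\leq2\tau\,(\ind(z)+1).$$
\end{lemma}

\begin{proof}
By the previous proof and the compactness of $\Sigma$, there are $\mathcal U$ and $\tau$ such that every orbit starting in $\mathcal U$ has a smooth field with negative second variation supported in $(-\tau,\tau)$. If $T\geq2\tau m$, we apply this at the times $\tau,3\tau,\dots,(2m-1)\tau$. We obtain $m$ such fields with disjoint supports in $(0,T)$, and hence $\ind(z)\geq m$.
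\end{proof}

The next fact is known from the theory of Green bundles (see \cite{PP94,CI99}). Here is a direct proof.

\begin{lemma}\label{brake}
The set $\mathcal N$ contains no point of zero velocity.
\end{lemma}

\begin{proof}
Let $\gamma$ be an orbit on $\Sigma$ with $\dot\gamma(0)=0$. The Jacobi field $J:=\dot\gamma$ does not vanish identically, because $\Sigma$ contains no rest points. Hence $\dot J(0)\neq0$. For $R>1$, let $\chi_R$ be equal to $1$ on $[0,R]$, decrease linearly to $0$ on $[R,2R]$, and vanish afterwards. Set $\xi_R:=\chi_RJ$ for $t\geq0$ and $\xi_R:=0$ for $t<0$. This field is Lipschitz, since $J(0)=0$. The Jacobi equation gives
$$Q_\gamma(\xi_R)=\int_0^\infty\Big[\dot\chi_R^2\langle AJ,J\rangle+\frac{d}{dt}\big(\chi_R^2\langle P,J\rangle\big)\Big]\,dt=\int_0^\infty\dot\chi_R^2\langle AJ,J\rangle\,dt .$$
As $\langle AJ,J\rangle=d_{vv}L[\dot\gamma,\dot\gamma]$ is bounded on $\Sigma$, we have $Q_\gamma(\xi_R)=O(1/R)$.

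Let $\eta$ be a smooth field supported in $(-1,1)$ with $\eta(0)=\dot J(0)$. The bilinear form associated with $Q_\gamma$ satisfies
$$Q_\gamma(\xi_R,\eta)=\int_0^1\frac{d}{dt}\langle P,\eta\rangle\,dt=-\langle A(0)\dot J(0),\dot J(0)\rangle=:-\beta<0 .$$
Thus $Q_\gamma(\xi_R+s\eta)=O(1/R)-2s\beta+s^2Q_\gamma(\eta)$. This is negative if we first fix $s>0$ small and then take $R$ large.
\end{proof}

\section{Existence results for subcritical energies}\label{subcritical}

We call an interval $I=[k_-,k_+]$ \textit{admissible} if one of the following holds:
\begin{enumerate}
\item[(a)] $\min H<k_-<k_+<e_0$;
\item[(b)] $e_0<k_-<k_+<c_u$.
\end{enumerate}
In case (b) there is a smooth contractible loop with negative $(L+k_+)$-action. We modify $L$ at infinity without changing it along this loop.

The minimax classes below are essentially those of \cite{Abb13,Con06}. As in \cite[Section 5]{Ass16}, their geometry comes from an estimate for short curves. We denote by $\ell(x)$ the length of a loop $x$, and we fix a point $q_0$ with $h(q_0)<k_-$.

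\begin{lemma}\label{short}
There are $r,\alpha>0$ with the following property. If $k\in I$, $x(0)=q_0$ and $\ell(x)\leq r$, then $\A_k(x,T)\geq0$ for all $T$. If moreover $\ell(x)=r$, then $\A_k(x,T)\geq\alpha$. In case (b) the condition $x(0)=q_0$ can be dropped.
\end{lemma}

\begin{proof}
With $\vartheta_q:=d_vL(q,0)$, the bound \eqref{growth} gives $L(q,v)\geq-h(q)+\vartheta_q(v)+a|v|^2$. Choose $\delta>0$ such that $h\leq k_--\delta$ near $q_0$. For a short loop $x$ through $q_0$ we have $|\int_x\vartheta|\leq C\ell(x)^2$, because in a chart the constant part of $\vartheta$ integrates to zero. Hence
$$\A_k(x,T)\geq\delta T+\frac aT\,\ell(x)^2-C\ell(x)^2\geq2\sqrt{a\delta}\,\ell(x)-C\ell(x)^2,$$
and the claim follows. In case (b) the constants can be chosen uniformly in $q_0\in M$.
\end{proof}

Set $X:=M$ in case (a) and $X:=\{q_0\}$ in case (b), and let $d:=\dim X+1\leq n+1$. Choose $T_0>0$ so small that the constant loops satisfy $\A_{k_+}(q,T_0)<\alpha/4$ for all $q\in M$. Define
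$$\Gamma:=\Big\{u\in C^0([0,1]\times X,\MM)\ \Big|\ u(0,q)=(q,T_0),\ \A_{k_+}(u(1,q))<0\ \ \forall q\in X\Big\},$$
$$c(k):=\inf_{u\in\Gamma}\max\,\A_k\circ u,\qquad k\in I .$$

\begin{lemma}\label{geometry}
The class $\Gamma$ is not empty, and $c$ is a non-decreasing function with $c\geq\alpha$.
\end{lemma}

\begin{proof}
Monotonicity is clear. In case (b), the constant loop $q_0$ can be joined to a contractible loop with negative action. Along any such path the length takes the value $r$, so $c\geq\alpha$ by Lemma \ref{short}.

Consider case (a), and fix $q_*$ with $h(q_*)>k_+$. Cover $M$ by open balls $U_1,\dots,U_m$, and choose smooth maps $\beta_j:U_j\times[0,1]\to M$ with $\beta_j(q,0)=q$ and $\beta_j(q,1)=q_*$. Choose smooth functions $\chi_j,\psi_j:M\to[0,1]$, compactly supported in $U_j$, such that $\chi_j=1$ on the support of $\psi_j$ and $\max_j\psi_j\equiv1$.

For $\Lambda>0$ and $(\lambda,q)\in[0,1]\times M$, we build a loop by concatenating $m$ excursions from $q$. The $j$-th excursion runs along $t\mapsto\beta_j(q,\lambda\chi_j(q)t)$ in time $1$, waits at the endpoint for the time $1+\Lambda\psi_j(q)$, and runs back in time $1$. If $q\notin U_j$, it stays at $q$ for the time $3$. This defines a continuous map $[0,1]\times M\to\MM$.

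For $\lambda=1$, the additional waiting times $\Lambda\psi_j(q)$ are spent at $q_*$. The $\A_{k_+}$-action is therefore at most $C-\Lambda(h(q_*)-k_+)$, with $C$ independent of $\Lambda$ and $q$, and it is negative for $\Lambda$ large. For $\lambda=0$ the loops are constant, and their periods can be deformed to $T_0$. Thus $\Gamma\neq\emptyset$.

Now let $u=(x,T)\in\Gamma$, and consider the map $e(\lambda,q):=x(\lambda,q)(0)$. By Lemma \ref{short} it suffices to find a point of $e^{-1}(q_0)$ at which the length equals $r$. Suppose that there is none. Then $e^{-1}(q_0)$ is the disjoint union of the compact sets $C_-$ and $C_+$ on which the length is, respectively, smaller and larger than $r$. The set $C_+$ misses $\{\lambda=0\}$, and by Lemma \ref{short} the set $C_-$ misses $\{\lambda=1\}$. Choose disjoint open neighborhoods $O_\pm$ of $C_\pm$ with the same properties.

Approximate $e$ by a smooth map $\tilde e$ with $\tilde e(0,\cdot)=\mathrm{id}$, and let $q_1$ be a regular value of $\tilde e$ close to $q_0$. Then $\tilde e^{-1}(q_1)\subset O_-\cup O_+$. The part lying in $O_-$ is a compact one-dimensional manifold whose boundary is the single point $(0,q_1)$, which is impossible.
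\end{proof}

We now run the monotonicity argument while keeping track of the index. Results of this kind for $C^2$ functionals can be found in \cite{FG94}.

\begin{prop}\label{struwe}
If $c$ is differentiable at $k\in(k_-,k_+)$, then $\A_k$ has a critical point $z$ with $\A_k(z)=c(k)$ and $\ind(z)\leq d$.
\end{prop}

\begin{proof}
Write $c_*:=c(k)$. We call a sequence $(u_i,\epsilon_i)\in\Gamma\times(0,+\infty)$ \textit{tight} if $\epsilon_i\to0$ and $\max\A_k\circ u_i\to c_*$. Its \textit{top sets} are
$$Z_i:=\operatorname{im}(u_i)\cap\{\A_k\geq c_*-\epsilon_i\}.$$
The elements of $\Gamma$ map $\{0,1\}\times X$ into $\{\A_k<\alpha/4\}$. So they remain in $\Gamma$ under any continuous modification which does not move the points of this sublevel.

\smallskip
\textit{Step 1: a tight sequence whose top sets have bounded periods.} Choose $D$ and $\epsilon_i\downarrow0$ with $c(k+\epsilon_i)\leq c_*+D\epsilon_i$. Then choose $u_i\in\Gamma$ with $\max\A_{k+\epsilon_i}\circ u_i\leq c_*+(D+1)\epsilon_i$. This sequence is tight, and on $Z_i$ we have
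$$T=\frac{\A_{k+\epsilon_i}-\A_k}{\epsilon_i}\leq D+2=:R .$$

Let $K$ be the set of critical points of $\A_k$ at level $c_*$ with $T\leq4R$. It is compact by Lemma \ref{PS}. Assume by contradiction that $\ind(z)>d$ for all $z\in K$; this includes the case $K=\emptyset$.

\smallskip
\textit{Step 2: pushing the top sets away from one critical point.} For $z\in K$, let $W,S,\kappa,\Psi$ be given by Lemma \ref{retraction} with $\mathcal O=\{\A_k>\alpha/2\}$. We claim that for every tight sequence, with top sets $Z_i$, there is another one whose top sets $Z_i'$ satisfy
\begin{equation}\label{push}
Z_i'\cap W=\emptyset,\qquad\sup_{w\in Z_i'}\dist(w,Z_i)\longrightarrow0 .
\end{equation}

Indeed, by Lemma \ref{retraction}(3) there is $\tilde u_i\in\Gamma$ which avoids $S$ and satisfies
$$\dist(\tilde u_i,u_i)\leq\epsilon_i,\qquad|\A_k\circ\tilde u_i-\A_k\circ u_i|\leq\epsilon_i/2$$
everywhere. Set $u_i':=\Psi\circ\tilde u_i\in\Gamma$ and $\epsilon_i':=\epsilon_i/2$. The new sequence is tight because $\Psi$ does not increase $\A_k$, and the image of $u_i'$ misses $W$. If $u_i'(p)\in Z_i'$, then $\A_k(u_i(p))\geq c_*-\epsilon_i$, that is, $u_i(p)\in Z_i$. Moreover, by Lemma \ref{retraction}(2),
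$$\kappa\,\dist\big(u_i'(p),\tilde u_i(p)\big)^2\leq\max\A_k\circ u_i-c_*+\epsilon_i\longrightarrow0 .$$
This proves \eqref{push}.

\smallskip
\textit{Step 3: pushing the top sets away from $K$.} By compactness, there are finitely many neighborhoods $W_1,\dots,W_m$ as in Step 2 and a number $\delta\in(0,1)$ such that the $\delta$-ball around any point of $K$ lies in some $W_j$. We apply Step 2 successively for $W_1,\dots,W_m$, starting from the sequence of Step 1. By \eqref{push}, each of the final top sets is contained in an $o(1)$-neighborhood of the corresponding top set at every earlier stage. We thus obtain a tight sequence, again denoted by $(u_i,\epsilon_i)$, such that for $i$ large
\begin{equation}\label{far}
T\leq2R\quad\text{and}\quad\dist(\cdot,K)\geq\delta/2\qquad\text{on }Z_i .
\end{equation}

\smallskip
\textit{Step 4: conclusion.} By Lemma \ref{PS} there is $\mu\in(0,\alpha/2)$ such that $\|d\A_k\|\geq\mu$ on
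$$\mathcal B:=\big\{|\A_k-c_*|\leq\mu,\ T\leq4R,\ \dist(\cdot,K)\geq\delta/4\big\}.$$
Let $\varphi:\R\to[0,1]$ be smooth, with $\varphi=0$ on $(-\infty,\alpha/4]$ and $\varphi=1$ on $[\alpha/2,+\infty)$. The vector field
$$-\varphi(\A_k)\,\frac{\nabla\A_k}{\sqrt{1+\|\nabla\A_k\|^2}}$$
has norm at most $1$, so its flow $\Theta_\sigma$ is complete. This flow preserves $\Gamma$ and does not increase $\A_k$.

Let $i$ be large and $w\in Z_i$. By \eqref{far}, for $\sigma\in[0,\delta/4]$ the point $\Theta_\sigma(w)$ has period at most $2Re^{1/4}\leq4R$ and distance at least $\delta/4$ from $K$. So either its action drops below $c_*-\mu$, or it remains in $\mathcal B$. In the second case the action decreases by at least $\delta\mu^2/(4\sqrt{1+\mu^2})$. Since $\max\A_k\circ u_i\to c_*$, in both cases $\A_k(\Theta_{\delta/4}(w))<c_*$ for $i$ large. The points of $\operatorname{im}(u_i)\setminus Z_i$ have action less than $c_*$ from the start. Hence $\max\A_k\circ\Theta_{\delta/4}\circ u_i<c_*$, which contradicts the definition of $c_*$.
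\end{proof}

\section{Existence of invariant sets}\label{invariant}

For high energies we use the following known result \cite{Con06,Abb13}: \textit{if $M$ is closed and $k>c_u$, then $H^{-1}(k)$ carries a periodic orbit.}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
By Lemma \ref{reduction} we may assume that $M$ is closed, $\Sigma=H^{-1}(k)$, $k>\min H$ and $k\neq e_0$. This reduction changes neither the orbits on $\Sigma$ nor their second variations. By the result just quoted we may also assume that $k\leq c_u$. Then every neighborhood of $k$ contains an admissible interval.

Monotone functions are differentiable almost everywhere. Proposition \ref{struwe} therefore gives energies $k_i\to k$ and periodic orbits $z_i=(x_i,T_i)$ with energy $k_i$ and $\ind(z_i)\leq n+1$.

Suppose that $\mathcal N=\emptyset$, and let $\mathcal U$ and $\tau$ be as in Lemma \ref{period}. Since $H$ is proper, $H^{-1}(k_i)\subset\mathcal U$ for $i$ large. Hence
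$$T_i\leq2\tau(n+2).$$
The periods are also bounded away from zero, because the Hamiltonian vector field has no zeros near the compact set $\Sigma$. Along a subsequence, both the initial conditions and the periods converge. The limit is a periodic orbit on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{herman}]
A periodic orbit is a proper closed invariant subset, since $\dim\Sigma\geq3$. If there is none, then $\mathcal N\neq\emptyset$ by Theorem \ref{dichotomy}. The set $\mathcal N$ is closed and invariant by Lemma \ref{closedset}. By Lemmas \ref{reduction} and \ref{brake}, it contains no point lying over $\partial N$. As $\partial N\neq\emptyset$, it is a proper subset of $\Sigma$. The corollary is the case $M=\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
If the flow on $\Sigma$ is minimal, then $N=M$ by Theorem \ref{main}. So $k>e_0$ and $\Sigma=H^{-1}(k)$. There are no periodic orbits on $\Sigma$, hence $k\leq c_u$ and, by Theorem \ref{dichotomy}, $\mathcal N\neq\emptyset$. Being closed and invariant, $\mathcal N$ is all of $\Sigma$.
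\end{proof}

\section{Electromagnetic systems and examples}\label{examples}

The Lagrangian dual to \eqref{em} is $L(q,v)=\frac12|v|^2+\vartheta_q(v)-V(q)$. Define a skew-symmetric endomorphism $Y$ by $\langle Yv,w\rangle=d\vartheta(w,v)$. The orbits solve $\nabla_t\dot\gamma=Y\dot\gamma-\nabla V$, and
\begin{align*}
Q_\gamma(\xi)=\int\Big[&|\nabla_t\xi|^2-\langle R(\xi,\dot\gamma)\dot\gamma,\xi\rangle+\langle Y\nabla_t\xi,\xi\rangle\\
&+\langle(\nabla_\xi Y)\dot\gamma,\xi\rangle-\nabla^2V(\xi,\xi)\Big]\,dt .
\end{align*}
Using an orthonormal basis $e_1,\dots,e_n$ of $T_qM$, set
$$\varrho(q,v):=\Ric(v,v)+\Delta V+\tfrac14|Y|^2-\sum_i\langle(\nabla_{e_i}Y)v,e_i\rangle,\qquad|Y|^2:=\sum_i|Ye_i|^2 .$$
The following is the classical Bonnet-Myers computation; compare \cite{Asz24}.

\begin{lemma}\label{trace}
If $\gamma$ has no conjugate points, then for every $\chi\in C^\infty_c(\R)$
$$\int\chi^2\varrho(\gamma,\dot\gamma)\,dt\leq n\int\dot\chi^2\,dt .$$
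\end{lemma}

\begin{proof}
Transport an orthonormal basis along $\gamma$ by the equation $\nabla_te_i=\frac12Ye_i$. It stays orthonormal because $Y$ is skew-symmetric. For $\xi=\chi e_i$ we have
$$|\nabla_t\xi|^2+\langle Y\nabla_t\xi,\xi\rangle=\dot\chi^2-\tfrac14\chi^2|Ye_i|^2 .$$
The claim follows by summing the inequalities $Q_\gamma(\chi e_i)\geq0$.
\end{proof}

\noindent\textbf{Periodic orbits.} If $\varrho>0$ on $\Sigma$, then Lemma \ref{trace}, applied to $\chi(t/s)$ with $s\to+\infty$, shows that $\mathcal N=\emptyset$. By Theorem \ref{dichotomy}, $\Sigma$ then carries a periodic orbit.

\begin{proof}[Proof of Corollary \ref{rotating}]
The Hamiltonian has the form \eqref{em} with $\vartheta_q=\langle\Omega\times q,\cdot\rangle$ and $V=\Phi-\frac12|\Omega\times q|^2$. Here $Yv=-2\,\Omega\times v$ is constant in $q$, $|Y|^2=8|\Omega|^2$ and $\Delta V=\Delta\Phi-2|\Omega|^2$. Thus $\varrho=\Delta\Phi>0$.
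\end{proof}

\noindent\textbf{Non-negative scalar curvature.} Here we combine Theorem \ref{closed} with the averaging argument of Hopf and Green \cite{Gre58}.

\begin{proof}[Proof of Corollary \ref{scalar}]
Suppose that the flow on $\Sigma$ is minimal. By Theorem \ref{closed}, we have $\max V=e_0<k\leq c_u$ and $\mathcal N=\Sigma$. In particular $d\vartheta$ does not vanish identically, since otherwise $c_u=e_0$.

The fiber of $\Sigma$ over $q$ is the sphere of radius $s(q):=\sqrt{2(k-V(q))}>0$. The invariant Liouville measure $\nu$ on $\Sigma$ is the product of $s^{n-2}d\mathrm{vol}$ with the uniform probability measure on the fibers. Integrating the inequality of Lemma \ref{trace} over all initial conditions gives
$$\int\chi^2\,dt\int_\Sigma\varrho\,d\nu\leq n\,\nu(\Sigma)\int\dot\chi^2\,dt .$$
Rescaling $\chi$ as above, we get $\int_\Sigma\varrho\,d\nu\leq0$. On the other hand, the term of $\varrho$ which is linear in $v$ has zero average on each fiber. Integrating by parts the term containing $\Delta V$, we find
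$$\int_\Sigma\varrho\,d\nu=\int_M\Big[\frac{\Scal}{n}\,s^n+(n-2)|\nabla V|^2s^{n-4}+\frac14|Y|^2s^{n-2}\Big]\,d\mathrm{vol}>0,$$
a contradiction.
\end{proof}

\noindent\textbf{An example.} We finally show that the surfaces in Corollary \ref{herman} need not be of contact type, and that $\mathcal N$ can contain any prescribed non-singular compact invariant set. The construction is based on Ma\~n\'e's Lagrangians.

Let $G$ be a vector field on $\R^n$, and let $K$ be a non-empty compact invariant set which lies in the open unit ball and contains no zeros of $G$. After multiplying $G$ by a positive function, we may assume that $|G|^2=2(1-|q|^2)$ near $K$. Consider
$$H(q,p):=\tfrac12|p+G(q)|^2+|q|^2-1 .$$
Then $\Sigma=H^{-1}(0)$ is a regular energy surface diffeomorphic to $S^{2n-1}$. Over a neighborhood of $K$ we have $H=\frac12|p|^2+p\cdot G$ and $L=\frac12|v-G|^2\geq0$. Hence $K\times\{0\}\subset\Sigma$ is invariant and carries the flow of $G$. Its orbits locally minimize the action, so they belong to $\mathcal N$.

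The Liouville form $p\,dq$ vanishes on $K\times\{0\}$. Since $H^1(\Sigma;\R)=0$, any other primitive of the symplectic form on $\Sigma$ differs from $p\,dq$ by an exact form. Evaluated on the Hamiltonian vector field, it therefore has zero average with respect to any invariant measure on $K\times\{0\}$. So it cannot be a contact form, and $\Sigma$ is not of contact type.

\end{document}
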